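\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\MY}{\operatorname{MY}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\Jac}{\operatorname{Jac}}

\begin{document}

\title[The Miyaoka--Yau defect and quarter-pinching]{Chern numbers, the Miyaoka--Yau defect,\\ and almost quarter-pinched metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Deraux and Seshadri proved that a compact manifold with an almost quarter-pinched negatively curved K\"ahler metric has Chern ratios close to those of a ball quotient. We show that a single numerical condition suffices. If the canonical bundle is ample, the deviation of every Chern number from Hirzebruch proportionality is at most a dimensional constant times the defect in the Miyaoka--Yau inequality. This gives their theorem with a quadratic rate, and a version for $L^2$ pinching. For surfaces we also answer their question about Riemannian metrics: a compact K\"ahler surface carrying any Riemannian metric with $-1-\delta\le\sec\le-1/4$, where $\delta\le 3/4$, has $3-2\delta\le c_1^2/c_2\le3$.
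\end{abstract}

\maketitle

\section{Introduction}

Throughout, $X$ is a compact connected K\"ahler manifold of complex dimension $n\ge2$, with canonical bundle $K$. For a partition $I=(i_1,\dots,i_t)$ of $n$, let $c_I$ be the corresponding Chern number and put
\[
\rho_I=(n+1)^{-n}\binom{n+1}{i_1}\cdots\binom{n+1}{i_t}.
\]
By Hirzebruch proportionality, a compact ball quotient has $c_I=\rho_Ic_1^n$. For a Riemannian metric on $X$ we consider the pinching condition
\[
-1-\delta\le\sec\le-\tfrac14. \tag{$P_\delta$}
\]

\subsection*{Previous results}
Deraux and Seshadri \cite{DS} proved that for each $\varepsilon>0$ there is $\delta(\varepsilon,n)>0$ such that a \emph{K\"ahler} metric satisfying $(P_\delta)$ forces $|c_I/c_J-\rho_I/\rho_J|<\varepsilon$ for all $I,J$. They asked whether a Riemannian metric satisfying $(P_\delta)$ is enough. For $\delta=0$, Hern\'andez \cite{Her} and Yau--Zheng \cite{YZ} showed that such a Riemannian metric exists only if $X$ is a ball quotient. For each $\delta>0$, Minemyer \cite{Mi1} constructed such metrics on K\"ahler manifolds that are not ball quotients.

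When $K$ is ample, Yau \cite{Y} proved that the \emph{Miyaoka--Yau defect}
\[
\MY(X)=\bigl(2(n+1)c_2-nc_1^2\bigr)\cdot K^{n-2}
\]
is nonnegative and vanishes only for ball quotients. See \cite{Mu} for recent characterizations of ball quotients by their Chern numbers. Du \cite{Du} proved reverse Yau inequalities for K\"ahler--Einstein manifolds. For the remaining Chern numbers, Chang--Lopez \cite{CL} (for $n=3$) and Du--Sun \cite{DuS} (for all $n$) proved that $|c_I|\le C_nK^n$. Sun \cite{Sun} obtained inequalities for higher Chern characters under Frobenius semipositivity hypotheses. To my knowledge, no earlier result shows that a small defect forces the other Chern ratios to be close to those of the ball.

\subsection*{New results}

\begin{mthm}\label{A}
For each $n\ge2$ there is a constant $C_n$ such that, for every $X$ with ample canonical bundle and every partition $I$ of $n$,
\[
\bigl|c_I(X)-\rho_I\,c_1^n(X)\bigr|\le C_n\MY(X).
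\]
In particular, if $\MY(X)/K^n$ is smaller than a constant depending only on $n$, then all Chern numbers are nonzero and
\[
\Bigl|\frac{c_I(X)}{c_J(X)}-\frac{\rho_I}{\rho_J}\Bigr|\le C_n'\,\frac{\MY(X)}{K^n}.
\]
\end{mthm}

There is no curvature hypothesis. The statement is trivial for $n=2$, and its content is in dimensions $n\ge3$. The linear order is optimal (Remark~\ref{covers}). Theorem~\ref{A} implies the theorem of \cite{DS} in the following stronger form, where $R_0$ is the curvature tensor of constant holomorphic sectional curvature $-1$.

\begin{mcor}\label{B}
There are $\delta_n,C_n''>0$ with the following property. Let $0\le\delta\le\delta_n$, and suppose that $X$ has a K\"ahler metric such that either
\begin{enumerate}
\item[(i)] $(P_\delta)$ holds, or
\item[(ii)] the K\"ahler class is a positive multiple of $c_1(K)$, and the mean value of $|R-R_0|^2$ is at most $\delta^2$.
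\end{enumerate}
Then $|c_I/c_J-\rho_I/\rho_J|\le C_n''\delta^2$ for all $I,J$.
\end{mcor}

In (ii) only the $L^2$ norm of the curvature is controlled, although the Chern--Weil integrands have degree $n$.

For surfaces, we answer the question of Deraux and Seshadri affirmatively, with explicit constants.

\begin{mthm}\label{C}
Let $X$ be a compact K\"ahler surface with a Riemannian metric satisfying $(P_\delta)$, where $0\le\delta\le\frac34$. The metric need not be related to the complex structure. Then
\[
3\ \ge\ \frac{c_1^2}{c_2}\ \ge\ 2+\frac{9-16\delta^2}{9+18\delta+10\delta^2}\ \ge\ 3-2\delta .
\]
In particular, a compact K\"ahler surface carrying a Riemannian metric with $-7<\sec\le-1$ has positive signature.
\end{mthm}

The preprint \cite{Mi2} announces a negative answer to the same question, which for $n=2$ would contradict Theorem~\ref{C}. The computation there shows that the \emph{difference} $c_1^2-3c_2$ is unbounded along a sequence of branched covers. This does not keep the \emph{ratio} away from $3$. The almost quarter-pinched metrics on those covers require collars of growing width around the branch locus. Remark~\ref{covers} shows that all Chern ratios then converge to those of the ball, in every dimension.

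For $n\ge3$ I do not settle the Riemannian question with $\delta$ independent of $X$. The following statement does hold in all dimensions.

\begin{mthm}\label{D}
If $X$ is not a ball quotient, there is $\delta=\delta(X)>0$ such that no Riemannian metric on $X$ satisfies $(P_\delta)$.
\end{mthm}

This applies to each of the Mostow--Siu surfaces and Deraux threefolds, for which \cite{DS} excluded almost quarter-pinched K\"ahler metrics.

\subsection*{Method}
We prove Theorem~\ref{A} by reduction modulo large primes $p$. The Deligne--Illusie extension \cite{DI} of $F^*\Omega$ by $\cO$ is semistable up to an error bounded independently of $p$. We show that \emph{all} cohomology groups of its suitably twisted tensor powers have dimension at most $C\MY(X)p^n+O(p^{n-1})$. Riemann--Roch then gives the theorem.

This extension is the inverse Cartier transform \cite{OV} of Simpson's Higgs bundle $\cO\oplus\Omega$. The use of that transform for Chern class inequalities is due to Langer \cite{L2}; see also Lan--Sheng--Zuo \cite{LSZ}. The resolution argument in Lemmas~\ref{res} and \ref{van} follows Arapura \cite{Ar}. Theorems~\ref{C} and \ref{D} use the Siu--Sampson formula, as do \cite{Her,YZ}.

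\section{Proof of Theorem~\ref{A}}

Write $\Omega=\Omega^1_X$ and $T=T_X$. For a bundle of rank $r$, let $\Delta=2rc_2-(r-1)c_1^2$. The class $\Delta/r^2$ is additive under tensor products and vanishes on line bundles.

By effective very ampleness \cite{Dem}, there is $m=m(n)\ge2$ such that $(m-1)K$ and $mK$ are very ample. Put
\[
H=mK,\quad \cO(1)=\cO(H),\quad d=H^n,
\]
\[
D=\Delta(\cO\oplus\Omega)\cdot H^{n-2}=m^{n-2}\MY(X)\ge0 .
\]

Fix an integer $s\ge1$. \emph{The letter $C$ denotes constants depending only on $n$ and $s$. Constants in $O(\cdot)$ may also depend on $X$, but not on the prime $p$ or the twist $j$ introduced below.} The $O$-terms will disappear in the limit $p\to\infty$.

We will use flags $X=X_n\supset\dots\supset X_1$ in which $X_{k-1}$ is a smooth member of $|\cO_{X_k}(1)|$. The bundle $\Omega_{X_k}(2)$ is globally generated, and
\[
T_{X_k}=\Lambda^{k-1}\Omega_{X_k}\otimes K^{-1}(k-n).
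\]
Since $K^{-1}(1)=K^{m-1}$ is globally generated,
\begin{equation}\label{gg}
T_{X_k}(2n)\ \text{is globally generated.}
\end{equation}
This argument also applies to the reductions modulo $p$ below.

\subsection{Resolutions and reduction modulo $p$}

\begin{lem}\label{res}
There is an integer $a=a(n,s)$ such that each $G\in\{\Omega^{\otimes i},T^{\otimes i}:0\le i\le s\}$ has a resolution by vector bundles
\[
0\to G_n\to L_{n-1}\to\dots\to L_0\to G\to0,
\]
where $L_l$ is a direct sum of copies of $K^{-b_l}$ and $0\le b_l<a$.
\end{lem}

\begin{proof}
The bundle $G'=G(2ns)$ is globally generated, and $\det G'=K^e$ with $|e|\le C$. Griffiths' vanishing theorem \cite[\S7.3]{Laz} gives $H^i(K\otimes G'\otimes\det G'\otimes A)=0$ for $i>0$ and every ample line bundle $A$. Hence $G$ is $b$-regular with respect to $\cO(1)$ for some $0\le b\le C$. In particular $G(b)$ is globally generated. Let $G_1$ be the kernel of
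\[
L_0=H^0(G(b))\otimes\cO(-b)\longrightarrow G .
\]

We claim that $G_1$ is $b'$-regular for $b'=b+n+1$. For $1\le i\le n$, Kodaira vanishing gives $H^i(L_0(b'-i))=0$. For $i\ge2$, regularity gives $H^{i-1}(G(b'-i))=0$. Finally, $H^0(L_0(b'-1))\to H^0(G(b'-1))$ is onto by Mumford's theorem \cite[\S1.8]{Laz}. Thus $H^i(G_1(b'-i))=0$ for all $i>0$, as claimed. Carrying out this construction $n$ times proves the lemma.
\end{proof}

The bundle $\Omega$ is slope semistable with respect to $H$, because $X$ has a K\"ahler--Einstein metric. Spread out $X$ and the resolutions over a smooth finitely generated $\mathbb Z$-subalgebra of $\mathbb C$. After localizing, we may assume that on every geometric fibre:
\begin{itemize}
\item $X$ is smooth and connected, and $(m-1)K$ and $mK$ are very ample;
\item the resolutions are exact sequences of vector bundles;
\item $\Omega$ is slope semistable, by openness of semistability.
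\end{itemize}
By relative Serre vanishing and base change, there is $j_0$ such that $H^i(K^j)=0$ on every fibre for $i>0$ and $j\ge j_0$.

For each large prime $p$, choose a fibre over $\overline{\mathbb F}_p$ and call it $X$ again. Its Chern numbers are unchanged. It lifts to $W_2(\overline{\mathbb F}_p)$, because the base is smooth over $\mathbb Z$. Let $F$ be its absolute Frobenius.

\begin{lem}\label{van}
For large $p$ and $0\le i\le s$, the group $H^l(X,F^*\Omega^{\otimes i}\otimes K^j)$ vanishes if $l>0$ and $j\ge ap$. It also vanishes if $l<n$ and $j\le-ap$.
\end{lem}

\begin{proof}
Pull back the resolution of $G$ by $F$ and tensor it with $K^j$, where $j\ge ap$. The $n$ middle terms are sums of line bundles $K^{j'}$ with $j'\ge p\ge j_0$, so they have no higher cohomology. Hence, for $l>0$,
\[
H^l(F^*G\otimes K^j)\cong H^{l+n}(F^*G_n\otimes K^j)=0 .
\]
Taking $G=\Omega^{\otimes i}$ gives the first assertion. Taking $G=T^{\otimes i}$ and using Serre duality gives the second.
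\end{proof}

\subsection{An almost semistable bundle}
Slopes $\mu=\deg/\operatorname{rank}$ are taken with respect to $H$. Thus $\mu(\cO(1))=d$ on each $X_k$. Let $w=\mu_{\max}-\mu_{\min}$ be the difference of the extreme Harder--Narasimhan slopes.

\begin{lem}\label{DI}
There is an extension $0\to\cO\to V'\to F^*\Omega\to0$ with $w(V')\le2n^2d$.
\end{lem}

\begin{proof}
We recall the construction of \cite{DI}. Choose lifts $F_\alpha$ of Frobenius on an affine cover of the $W_2$-lifting of $X$. For a local function $x$ with lift $\tilde x$, write $F_\alpha^*\tilde x=\tilde x^p+pu_\alpha$. The formulas
\[
\zeta_\alpha(F^*dx)=x^{p-1}dx+du_\alpha,\qquad h_{\alpha\beta}(F^*dx)=u_\alpha-u_\beta
\]
define $\cO$-linear maps $\zeta_\alpha:F^*\Omega\to\Omega$ and a cocycle $h_{\alpha\beta}:F^*\Omega\to\cO$. Here $F^*\eta$ denotes the section $1\otimes\eta$ of $F^*\Omega$. For every local $1$-form $\eta$,
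\[
(\zeta_\alpha-\zeta_\beta)(F^*\eta)=d\bigl(h_{\alpha\beta}(F^*\eta)\bigr).
\]
Moreover, $\zeta_\alpha(F^*\eta)$ represents the inverse Cartier class of $\eta$. By the Cartier isomorphism, it is the differential of a rational function only if $\eta=0$.

Define $V'$ by gluing copies of $\cO\oplus F^*\Omega$ through $(u,e)_\alpha=(u+h_{\alpha\beta}(e),e)_\beta$. Let $\nabla^{\rm can}$ be the connection on $F^*\Omega$ for which all $F^*\eta$ are horizontal. By the identity above, the formulas
\[
\nabla(u,e)_\alpha=(du+\zeta_\alpha(e),\nabla^{\rm can}e)_\alpha
\]
define a global connection on $V'$.

We claim that every nonzero $\nabla$-invariant subsheaf $N\subset V'$ has $\mu(N)\le\mu(V')$. By Cartier descent, the saturation of its image in $F^*\Omega$ is $F^*A$ for a subsheaf $A\subset\Omega$, of rank $\ell$ say. If $\ell=0$, then $N\subset\cO$ and $\mu(N)\le0<\mu(V')$. If $\ell>0$, choose a rational section $(u,F^*\eta)_\alpha$ of $N$ with $\eta\ne0$. Its covariant derivative is $(du+\zeta_\alpha(F^*\eta),0)_\alpha\neq0$. Thus $N\cap\cO\ne0$, and $N$ has rank $\ell+1$. Since $\Omega$ is semistable of positive slope,
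\[
\mu(N)\le\frac{p\deg A}{\ell+1}\le\frac{\ell}{\ell+1}\,p\mu(\Omega)\le\frac n{n+1}\,p\mu(\Omega)=\mu(V').
\]
This proves the claim.

It follows that no proper nonzero term $N$ of the Harder--Narasimhan filtration of $V'$ is invariant. So $\nabla$ induces a nonzero $\cO$-linear map $N\to(V'/N)\otimes\Omega$. By \eqref{gg}, $\Omega$ is a subbundle of a sum of copies of $\cO(2n)$. Therefore $\mu_{\min}(N)\le\mu_{\max}(V'/N)+2nd$. Consecutive Harder--Narasimhan slopes thus differ by at most $2nd$, and there are at most $n+1$ of them.
\end{proof}

Put
\[
q=\lfloor p/(n+1)\rfloor,\qquad V=V'\otimes K^{-q},\qquad W=V^{\otimes s},\qquad r=\operatorname{rank}W=(n+1)^s .
\]
Then $c_1(W)$ is a bounded multiple of $K$, and
\begin{equation}\label{disc}
\Delta(W)\cdot H^{n-2}=s(n+1)^{2s-2}Dp^2 .
\end{equation}

\subsection{Restriction to a curve}
We use three results from Langer's paper \cite{L1}. Let $Y$ be a smooth projective variety of dimension $k\ge2$ in characteristic $p$, let $H$ be very ample on $Y$, and let $E$ be a bundle of rank $r$ and slope $\mu$. Put $L_{\max}(E)=\lim_e p^{-e}\mu_{\max}(F^{e*}E)$, and define $L_{\min}$ similarly.

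\begin{enumerate}
\item[(L1)] If $T_Y(cH)$ is globally generated, with $c\ge0$, then $L_{\max}-\mu_{\max}$ and $\mu_{\min}-L_{\min}$ lie between $0$ and $\frac{r-1}{p-1}cH^k$ \cite[Corollary 2.5]{L1}.
\item[(L2)] $L_{\max}$ and $L_{\min}$ are additive under tensor products. Indeed, a high Frobenius pullback has strongly semistable Harder--Narasimhan factors, and strong semistability is preserved by tensor products (Ramanan--Ramanathan) \cite[Theorems 2.7 and 6.1]{L1}.
\item[(L3)] Suppose that the restriction of $E$ to a general member of $|H|$ is not semistable, and that its Harder--Narasimhan factors have ranks $r_i$ and slopes $\mu_i$. Then \cite[Theorem 3.1]{L1}
\[
\sum_{i<j}r_ir_j(\mu_i-\mu_j)^2\le H^k\,\bigl(\Delta(E)\cdot H^{k-2}\bigr)+r^2(L_{\max}-\mu)(\mu-L_{\min}).
\]
\end{enumerate}

By Lemma~\ref{DI}, (L1) and (L2), we have $w(W)=O(1)$. Choose the flag $X_n\supset\dots\supset X_1$ to be general. Then (L1), (L3), \eqref{gg} and \eqref{disc} give
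\[
w(W|_{X_{k-1}})^2\le C\,dDp^2+C\,w(W|_{X_k})^2+O(1).
\]
Hence $w(W|_{X_1})^2\le C\,dDp^2+O(1)$.

From now on, $r_i$ and $\mu_i$ denote the Harder--Narasimhan ranks and slopes of $W|_{X_1}$. Since $\mu(W)=O(1)$, we obtain
\begin{equation}\label{slopes}
\sum r_i\mu_i=O(1),\qquad \frac1d\sum r_i\mu_i^2\le CDp^2+O(1).
\end{equation}

\subsection{Bounding the cohomology}
Write $h^l_k(j)=\dim H^l(X_k,W(j)|_{X_k})$, and put $B=a+s+1$. Note that $B$ depends only on $n$ and $s$.

\begin{prop}\label{coh}
Let $2\le k\le n$ and $|j|\le Bp$. Then
\[
h^l_k(j)\le CDp^k+O(p^{k-1})
\]
in each of the following cases: $0<l<k$; $l=0$ and $j\le0$; $l=k$ and $j\ge0$.
\end{prop}

\begin{proof}
The bundle $W(j)$ has a filtration whose factors have the form $F^*\Omega^{\otimes i}\otimes K^{mj-sq}$ with $0\le i\le s$. Apply Lemma~\ref{van} to these factors, and then use the sequences
\[
0\to W(j-1)|_{X_k}\to W(j)|_{X_k}\to W(j)|_{X_{k-1}}\to0 .
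\]
For large $p$, this shows that $h^l_k(j)=0$ if $l>0$ and $j\ge Bp$, and also if $l<k$ and $j\le-Bp$. Starting from these vanishings, the same sequences give, for $k\ge2$ and $|j|\le Bp$,
\begin{align}
h^l_k(j)&\le\sum_{-Bp<j'\le j}h^l_{k-1}(j') &&(l<k),\label{up}\\
h^l_k(j)&\le\sum_{j<j'\le Bp}h^{l-1}_{k-1}(j') &&(l>0).\label{down}
\end{align}

We first treat $k=2$. Write $x_\pm=\max(\pm x,0)$. A semistable bundle of rank $\ell$ and slope $\mu$ on a curve has $h^0\le\ell(\mu_++1)$, since it has no sections after twisting down by $\lfloor\mu_+\rfloor+1$ points. The genus of $X_1$ is independent of $p$. Using Serre duality for $h^1$, we get
\[
h^0_1(j)\le\sum r_i(\mu_i+jd)_++O(1),\qquad h^1_1(j)\le\sum r_i(\mu_i+jd)_-+O(1).
\]
By \eqref{slopes}, $\mu_i=O(p)$. Summing in \eqref{up} and \eqref{down} therefore gives
\begin{equation}\label{surf}
\begin{split}
h^0_2(j)&\le\frac1{2d}\sum r_i(\mu_i+jd)_+^2+O(p),\\
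h^2_2(j)&\le\frac1{2d}\sum r_i(\mu_i+jd)_-^2+O(p).
\end{split}
\end{equation}
With \eqref{slopes}, this proves the bounds for $h^0_2(j)$ when $j\le0$ and for $h^2_2(j)$ when $j\ge0$.

Since $c_1(W)$ is a bounded multiple of $K$, Riemann--Roch on $X_2$ reads
\[
\chi(X_2,W(j))=\frac{rdj^2}2-\frac{\Delta(W)\cdot H^{n-2}}{2r}+O(p).
\]
Add the two inequalities \eqref{surf} and subtract this identity. The terms $rdj^2/2$ cancel, and the cross term $j\sum r_i\mu_i$ is $O(p)$. Thus, by \eqref{disc} and \eqref{slopes},
\[
h^1_2(j)\le\frac1{2d}\sum r_i\mu_i^2+\frac{\Delta(W)\cdot H^{n-2}}{2r}+O(p)\le CDp^2+O(p).
\]

For $k\ge3$ we use induction, applying \eqref{up} if $l\le k-2$ and \eqref{down} if $l\ge k-1$. In each case of the proposition, every summand is covered by the inductive hypothesis. There are at most $2Bp$ summands, which gives the stated bound.
\end{proof}

\subsection{Conclusion}
At $j=0$, Proposition~\ref{coh} bounds every cohomology group. Hence every direct summand $U$ of $V^{\otimes s}$ satisfies
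\begin{equation}\label{chi}
|\chi(X_k,U)|\le CDp^k+O(p^{k-1})\qquad(2\le k\le n).
\end{equation}
For $p>n+1$ this applies to $U=\Lambda^{\nu_1}V\otimes\dots\otimes\Lambda^{\nu_t}V$, with $s=\sum\nu_i$.

Let $y_0,\dots,y_n$ be the Chern roots of $\cO\oplus\Omega$, and put $x_i=y_i-K/(n+1)$. Then $\sum x_i=0$. The Chern roots of $V$ are
\[
py_i-qK=px_i+\epsilon_pK,\qquad 0\le\epsilon_p<1 .
\]
Let $\sigma_i$ be the elementary symmetric polynomials, and let $P_{\nu,k}(x)$ be the part of degree $k$ in $\prod_i\sigma_{\nu_i}(e^{x_0},\dots,e^{x_n})$. Riemann--Roch gives
\[
\chi(X_k,U)=p^k\,P_{\nu,k}(x)\cdot H^{n-k}+O(p^{k-1}).
\]
The number $P_{\nu,k}(x)\cdot H^{n-k}$ is a combination of Chern numbers of the original complex manifold, so it is independent of $p$. Divide \eqref{chi} by $p^k$ and let $p\to\infty$. We obtain
\[
|P_{\nu,k}(x)\cdot H^{n-k}|\le C(n,\nu)\,D\qquad(2\le k\le n).
\]

Now let $Q$ be any homogeneous symmetric polynomial of degree $k$, with $2\le k\le n$. It is the part of degree $k$ in $Q(e^{x_0}-1,\dots,e^{x_n}-1)$, and the latter is a polynomial in the $\sigma_i(e^{x_0},\dots,e^{x_n})$. So $Q$ is a finite linear combination of the $P_{\nu,k}$, with coefficients independent of $X$. Therefore
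\[
|Q(x)\cdot K^{n-k}|\le C(n,Q)\MY(X).
\]
Finally, substituting $y_i=x_i+K/(n+1)$ gives
\[
(-1)^nc_I(X)=\prod_{i\in I}\sigma_i(y)=\rho_IK^n+\sum_{k=2}^nQ_{I,k}(x)\cdot K^{n-k}
\]
for universal symmetric polynomials $Q_{I,k}$ of degree $k$. There is no term with $k=1$, because $\sum x_i=0$. This proves Theorem~\ref{A}. \qed

\section{K\"ahler pinching and branched covers}

\begin{proof}[Proof of Corollary~\ref{B}]
In this proof all constants depend only on $n$. By Theorem~\ref{A}, it suffices to show that $K$ is ample and $\MY(X)/K^n=O(\delta^2)$.

Let $P$ be a homogeneous $U(n)$-invariant polynomial on the space of K\"ahler curvature tensors, with $P(R_0)=0$. Its gradient at $R_0$ is an invariant tensor, hence a multiple of $R_0$. By Euler's identity the gradient is also orthogonal to $R_0$. So $dP(R_0)=0$. This applies to the polynomials defined by
\[
\Phi(R)\wedge(-c_1(R))^{n-2}=P_1(R)\,\omega^n,\qquad \Phi(R)\wedge\omega^{n-2}=P_2(R)\,\omega^n,
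\]
where $\Phi(R)=2(n+1)c_2(R)-nc_1(R)^2$ vanishes at $R_0$.

(i) The argument of \cite{DS} gives $|R-R_0|=O(\delta)$, as we now recall. Berger's inequality \cite{Ber} says that if the sectional curvatures lie in an interval of length $L$, then $|R(e_1,e_2,e_3,e_4)|\le\frac23L$ for orthonormal $e_i$. For orthonormal $u,Ju,v,Jv$ it gives
\[
-\tfrac12-\tfrac23\delta\le R(u,Ju,v,Jv)=\sec(u,v)+\sec(u,Jv)\le-\tfrac12 .
\]
Thus both sectional curvatures are $-\frac14+O(\delta)$. Writing $\Hol$ for holomorphic sectional curvature, we have the identity
\begin{multline*}
R(u-Jv,Ju+v,u+Jv,Ju-v)\\=\Hol(u)+\Hol(v)+2\sec(u,Jv)-2\sec(u,v).
\end{multline*}
Its left side is $-2+O(\delta)$ by the preceding estimate. Since $\Hol\ge-1-\delta$, it follows that $\Hol=-1+O(\delta)$. Polarization gives $|R-R_0|=O(\delta)$.

For small $\delta$ the Ricci curvature is then uniformly negative. So $K$ is ample and $K^n\ge c\int\omega^n$ with $c>0$. Also $P_1(R)=O(\delta^2)$, and integration gives the claim.

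(ii) Here $c_1(K)=\lambda[\omega]$ with $\lambda>0$, so $K$ is ample. Averaging the scalar curvature gives $\lambda=\lambda_0+O(\delta)$, where $\lambda_0>0$ is the value for $R_0$. Since $P_2$ is quadratic, $P_2(R)=P_2(R-R_0)\le C|R-R_0|^2$ for all $R$. Hence
\[
\frac{\MY(X)}{K^n}=\frac{\int P_2(R)\,\omega^n}{\lambda^2\int\omega^n}=O(\delta^2).\qedhere
\]
\end{proof}

\begin{rem}\label{covers}
Let $\pi:Y\to M$ be a cyclic cover of a compact ball quotient, of fixed degree $k\ge2$, branched along a smooth totally geodesic divisor $N$. Such $Y$ have negatively curved K\"ahler metrics and are not ball quotients \cite{ST}. Comparing logarithmic cotangent bundles gives
\[
c(\Omega_Y)=\pi^*\Bigl(c(\Omega_M)\,\frac{1-N/k}{1-N}\Bigr).
\]
On $N$, the classes $c_i(\Omega_M)$ and $[N]$ restrict to universal multiples of powers of the K\"ahler class. Hence
\[
c_I(Y)=k\,c_I(M)+\gamma(n,k,I)\vol(N).
\]
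If the width of an embedded collar of $N$ tends to infinity, then $\vol(N)/\vol(M)\to0$. All Chern ratios of $Y$ then tend to those of the ball.

Such sequences exist in every dimension \cite{GH}, so $\MY/K^n$ takes arbitrarily small positive values. For $I=(2,1,\dots,1)$ one has $|c_I-\rho_Ic_1^n|=\MY/(2n+2)$. The linear order in Theorem~\ref{A} therefore cannot be improved.
\end{rem}

\section{Proof of Theorem~\ref{C}}

\subsection{The Siu--Sampson inequality}
Let $h$ be a negatively curved Riemannian metric on $X$. Let $S$ be minus its curvature operator, extended to a Hermitian operator on complex bivectors. For orthonormal vectors $e_i$ write
\[
e_{ij}=e_i\wedge e_j,\qquad k_{ij}=\langle Se_{ij},e_{ij}\rangle=-\sec(e_i,e_j),\qquad S_{1234}=\langle Se_{12},e_{34}\rangle .
\]

Fix any K\"ahler metric $g$ on $X$. By the Eells--Sampson theorem, the identity is homotopic to a harmonic map $f:(X,g)\to(X,h)$. Let $Z_1,\dots,Z_n$ be a unitary frame of $T^{1,0}X$, and put $f_a=df(Z_a)$. The Siu--Sampson formula \cite{Siu,Sa} expresses the following integral as a negative multiple of $\int|\nabla^{0,1}\partial f|^2$. Hence
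\begin{equation}\label{SS}
\int_X\sum_{a<b}\langle S(f_a\wedge f_b),f_a\wedge f_b\rangle\,dv_g\le0 .
\end{equation}

Every decomposable complex bivector is a multiple of one of the form
\[
\xi=(e_1+i\lambda e_2)\wedge(e_3+i\mu e_4),\qquad \lambda,\mu\in[0,1],
\]
with $e_1,\dots,e_4$ orthonormal. To see this, choose a unitary basis of the complex plane that diagonalizes the complex bilinear extension of $h$, with nonnegative diagonal entries. The real and imaginary parts of the two basis vectors are then mutually orthogonal. By the Bianchi identity,
\begin{equation}\label{cx}
\langle S\xi,\xi\rangle=k_{13}+\lambda^2\mu^2k_{24}+\mu^2k_{14}+\lambda^2k_{23}-2\lambda\mu S_{1234}.
\end{equation}

\subsection{Four-dimensional algebra}
Now let $n=2$, and give $X$ its complex orientation. Rescale $h$ so that
\[
1\le-\sec\le1+3t,\qquad t=1+\tfrac43\delta\in[1,2].
\]
With respect to $\Lambda^2=\Lambda^+\oplus\Lambda^-$, write
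\[
S=\begin{pmatrix}s+A_+&Z\\ Z^*&s+A_-\end{pmatrix},
\]
where $s$ is now a scalar and $A_\pm$ are trace free. Let $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ and $\beta=(\beta_1,\beta_2,\beta_3)$ be the eigenvalues of $A_+$ and $A_-$, in increasing order.

For unit vectors $x\in\Lambda^+$ and $y\in\Lambda^-$, both $(x\pm y)/\sqrt2$ are unit decomposable bivectors. Averaging their curvatures gives
\begin{equation}\label{con}
1\le s+\tfrac12(\alpha_1+\beta_1),\qquad s+\tfrac12(\alpha_3+\beta_3)\le1+3t .
\end{equation}
These conditions define a simplex (compare \cite{BKM}), and we use its barycentric coordinates. Put $u=(-1,-1,2)$ and $v=(-2,1,1)$. Define continuous functions $\theta_1,\dots,\theta_6$ with sum $1$ by
\begin{gather*}
\alpha=2t(\theta_3u+\theta_4v),\qquad \beta=2t(\theta_5u+\theta_6v),\\
s=1+t(3\theta_2+\theta_3+2\theta_4+\theta_5+2\theta_6).
\end{gather*}
The ordering of the eigenvalues says that $\theta_3,\dots,\theta_6\ge0$. The inequalities \eqref{con} say that $\theta_2\ge0$ and $\theta_1\ge0$. Set
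\begin{equation}\label{tau}
\tau=1+s-\tfrac34\alpha_3+\tfrac14\beta_1=2+t\bigl(3\theta_2-2\theta_3+\tfrac12\theta_4+\tfrac12\theta_5+\theta_6\bigr).
\end{equation}

\begin{lem}\label{alg}
Every decomposable complex bivector $\xi$ satisfies $\langle S\xi,\xi\rangle\ge\frac12\tau\,\langle*\xi,\xi\rangle$.
\end{lem}

\begin{proof}
Take $\xi$ in the normal form above. For $k,k'\in[1,9]$ we have
\[
\sqrt{kk'}\ge\sqrt k+\sqrt{k'}-1\ge\tfrac14(k+k'+2).
\]
So \eqref{cx} and the arithmetic--geometric mean inequality give
\[
\langle S\xi,\xi\rangle\ge2\lambda\mu\Bigl(1+\tfrac14(k_{13}+k_{24}+k_{14}+k_{23})-S_{1234}\Bigr).
\]

Suppose first that the frame is positively oriented. Then $\langle*\xi,\xi\rangle=4\lambda\mu$. Let $a_\pm$ be the value of the quadratic form $A_\pm$ on $(e_{12}\pm e_{34})/\sqrt2$. Then
\[
k_{12}+k_{34}=2s+a_++a_-,\qquad S_{1234}=\tfrac12(a_+-a_-).
\]
Since $\sum_{i<j}k_{ij}=6s$, we obtain
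\begin{equation}\label{pos}
\langle S\xi,\xi\rangle\ge2\lambda\mu\bigl(1+s-\tfrac34a_++\tfrac14a_-\bigr)\ge2\lambda\mu\,\tau .
\end{equation}

If the frame is negatively oriented, then $\langle*\xi,\xi\rangle=-4\lambda\mu$. The same argument gives $\langle S\xi,\xi\rangle\ge2\lambda\mu\tau'$, where $\tau'$ is obtained from $\tau$ by exchanging $(\theta_3,\theta_4)$ and $(\theta_5,\theta_6)$. By \eqref{tau},
\[
\tau+\tau'\ge4-\tfrac32t(\theta_3+\theta_5)\ge0 .
\]
Thus $\langle S\xi,\xi\rangle\ge-2\lambda\mu\tau$, as required.
\end{proof}

\subsection{Integration}
For $\xi=f_1\wedge f_2$, the number $\langle*\xi,\xi\rangle$ is the Jacobian of $f$, because $Z_1\wedge Z_2\wedge\bar Z_1\wedge\bar Z_2$ is the positive unit $4$-vector. Since $f$ has degree one, \eqref{SS} and Lemma~\ref{alg} give
\[
\int_X\tau\,dv_h=\int_Xf^*(\tau\,dv_h)\le0 .
\]
This inequality involves only $h$, so we need no estimates for $f$ or $g$.

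Denote averages with respect to $dv_h$ by a bar, and put $\eta=\bar\theta_2+\bar\theta_4+\bar\theta_6\ge0$. By \eqref{tau}, the inequality $\bar\tau\le0$ implies
\begin{equation}\label{avg}
2\bar\theta_3+\bar\theta_4\ge\frac2t+\eta .
\end{equation}
The signature $\sigma$ and the Euler characteristic $\chi$ are given by
\begin{align*}
12\pi^2\sigma&=\int(|\alpha|^2-|\beta|^2)\,dv_h,\\
8\pi^2\chi&=\int(6s^2+|\alpha|^2+|\beta|^2-2|Z|^2)\,dv_h .
\end{align*}
Recall that $\chi>0$ for a negatively curved closed $4$-manifold (Milnor--Chern).

Put $z=\theta_3+\frac12\theta_4$. Since $|u|^2=|v|^2=6$ and $u\cdot v=3$, we have $|\alpha|\ge2\sqrt6\,tz$ and $|\beta|\le2\sqrt6\,t(1-z)$. Hence $|\alpha|^2-|\beta|^2\ge24t^2(2z-1)$. By \eqref{avg},
\[
12\pi^2\sigma\ge24\bigl(t(2-t)+t^2\eta\bigr)\vol(h).
\]

The function $s^2+\frac16(|\alpha|^2+|\beta|^2)$ is convex in $\theta$. Its values at the vertices $\theta_i=1$ are as follows.
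\[
\begin{array}{c|cccc}
i&1&2&3,\,5&4,\,6\\ \hline
\text{value}&1&1+6t+9t^2&1+2t+5t^2&1+4t+8t^2
\end{array}
\]
Since $t\ge1$, it follows that
\[
8\pi^2\chi\le6\bigl(1+2t+5t^2+8t^2\eta\bigr)\vol(h).
\]
Using $0\le8t(2-t)\le8\le1+2t+5t^2$, we conclude that
\[
\frac{3\sigma}{\chi}\ge\frac{8t(2-t)+8t^2\eta}{1+2t+5t^2+8t^2\eta}\ge\frac{8t(2-t)}{1+2t+5t^2}=\frac{9-16\delta^2}{9+18\delta+10\delta^2}.
\]
The last fraction is at least $1-2\delta$, because
\[
(1-2\delta)(9+18\delta+10\delta^2)=9-26\delta^2-20\delta^3 .
\]
As $c_1^2=2\chi+3\sigma$ and $c_2=\chi$, this proves the lower bounds. It also gives $\sigma>0$ when $\delta<\frac34$.

Finally, $c_1^2>0$ and $\pi_1(X)$ is infinite, so $X$ is of general type by the classification of surfaces. The upper bound is then the Bogomolov--Miyaoka--Yau inequality. \qed

\section{Proof of Theorem~\ref{D}}

We need a pointwise fact of the kind used in \cite{Her,YZ}.

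\begin{lem}\label{rig}
Let $S$ be minus an algebraic curvature operator on $\mathbb R^{2n}$ with $-4\le\sec\le-1$. Suppose that $z_1,\dots,z_n,\bar z_1,\dots,\bar z_n$ is a basis of $\mathbb C^{2n}$ and that
\[
\sum_{a<b}\langle S(z_a\wedge z_b),z_a\wedge z_b\rangle=0.
\]
Then the Ricci curvature is constant, equal to $-2(n+1)$.
\end{lem}

\begin{proof}
Berger's inequality gives $|S_{1234}|\le2$. So by \eqref{cx},
\[
\langle S\xi,\xi\rangle\ge(1+\lambda^2)(1+\mu^2)-4\lambda\mu\ge0 .
\]
If $\langle S\xi,\xi\rangle=0$, then $\lambda=\mu=1$ and $k_{13}=k_{14}=k_{23}=k_{24}=1$.

The sum in the hypothesis has nonnegative terms, and it is unchanged when the $z_a$ are recombined by a unitary matrix. Hence $\langle S\xi,\xi\rangle=0$ for every complex $2$-plane $\xi$ in the span $P$ of the $z_a$. All these planes are therefore totally isotropic. So $P=\{e+iJe:e\in\mathbb R^{2n}\}$ for an orthogonal complex structure $J$.

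Consider any orthonormal frame $e_1$, $e_2=Je_1$, $e_3$, $e_4=Je_3$. We have shown that $k_{13}=k_{14}=1$. Apply \eqref{tau} and \eqref{pos}, with $t=1$, to the restriction of the curvature tensor to the oriented span of this frame. They give $0\ge\tau\ge2-2\theta_3$. Thus $\theta_3=1$, so $s=2$ and $A_-=0$, and equality in \eqref{pos} gives $a_+=4$. Then $k_{12}+k_{34}=8$, which forces $k_{12}=4$. Hence $\Ric(e_1,e_1)=-4-2(n-1)$ for every unit vector $e_1$.
\end{proof}

Suppose that $X$ has metrics $h_i$ with $-4-\delta_i\le\sec\le-1$ and $\delta_i\to0$. We show that $X$ is a ball quotient.

Belegradek \cite{Bel} proved that closed manifolds of fixed dimension at least $3$, with fixed fundamental group and curvature in a fixed compact interval of negative numbers, form a precompact family in the Lipschitz topology. So the $h_i$ have bounded diameter, and volume bounded below. Apply the Cheeger--Gromov compactness theorem (see \cite{An}). After passing to a subsequence and pulling back by diffeomorphisms, the $h_i$ converge to a metric $h$ in $C^1$ and weakly in $W^{2,q}$, for a fixed $q>2n$.

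Fix a K\"ahler metric $g$, and let $\phi_i:(X,g)\to(X,h_i)$ be harmonic maps homotopic to the identity. They minimize energy in their homotopy class, so their energies are bounded. The Bochner inequality $\Delta_g|d\phi_i|^2\ge-C(g)|d\phi_i|^2$ and the mean value inequality then bound $|d\phi_i|$ uniformly.

Let $\psi_i$ be the integrand of \eqref{SS} for $\phi_i$. By \eqref{cx} and Berger's inequality, $\psi_i\ge-C\delta_i$ with $C$ independent of $i$. Since $\int\psi_i\le0$, we have $\psi_i\to0$ in $L^1$. After passing to a subsequence, $\psi_i\to0$ almost everywhere. At each point of convergence,
\[
|\Jac\phi_i|\cdot\bigl|\Ric(h_i)+2(n+1)h_i\bigr|\circ\phi_i\longrightarrow0 .
\]
Indeed, express $d\phi_i$ and the curvature of $h_i$ in orthonormal frames. Any subsequential limit either has zero Jacobian or satisfies the hypotheses of Lemma~\ref{rig}.

The maps $\phi_i$ are onto. By dominated convergence and the area formula, $\Ric(h_i)+2(n+1)h_i\to0$ in $L^1$. The curvature tensors of $h_i$ converge weakly to that of $h$. Hence $h$ is Einstein and satisfies $-4\le\sec\le-1$ almost everywhere.

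By elliptic regularity, $h$ is smooth in harmonic coordinates. These coordinates define a smooth structure that is $C^1$-equivalent, and hence diffeomorphic, to that of $X$. So $X$ carries a smooth metric with $-4\le\sec\le-1$. By \cite{Her,YZ}, it is a ball quotient. \qed

\begin{thebibliography}{99}

\bibitem{An} M. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).

\bibitem{Ar} D. Arapura, \emph{Frobenius amplitude and strong vanishing theorems for vector bundles}, Duke Math. J. 121 (2004).

\bibitem{Bel} I. Belegradek, \emph{Lipschitz precompactness for closed negatively curved manifolds}, Proc. Amer. Math. Soc. 127 (1999), 1201--1208.

\bibitem{Ber} M. Berger, \emph{Sur quelques vari\'et\'es riemanniennes suffisamment pinc\'ees}, Bull. Soc. Math. France 88 (1960), 57--71.

\bibitem{BKM} R. Bettiol, M. Kummer, R. Mendes, \emph{Geography of pinched four-manifolds}, arXiv:2106.02138.

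\bibitem{CL} M.-C. Chang, A. F. Lopez, \emph{A linear bound on the Euler number of threefolds of Calabi--Yau and of general type}, Manuscripta Math. 105 (2001).

\bibitem{DI} P. Deligne, L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987), 247--270.

\bibitem{Dem} J.-P. Demailly, \emph{Effective bounds for very ample line bundles}, Invent. Math. 124 (1996), 243--261.

\bibitem{DS} M. Deraux, H. Seshadri, \emph{Almost quarter-pinched K\"ahler metrics and Chern numbers}, Proc. Amer. Math. Soc. 139 (2011), 2571--2576.

\bibitem{Du} R. Du, \emph{Pinched theorem and the reverse Yau's inequalities for compact K\"ahler--Einstein manifolds}, arXiv:2403.09348.

\bibitem{DuS} R. Du, H. Sun, \emph{Inequalities of Chern classes on nonsingular projective $n$-folds of Fano and general type with ample canonical bundle}, arXiv:1712.03458.

\bibitem{GH} H. Guenancia, U. Hamenst\"adt, \emph{K\"ahler--Einstein metrics of negative curvature}, arXiv:2503.02838.

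\bibitem{Her} L. Hern\'andez, \emph{K\"ahler manifolds and $1/4$-pinching}, Duke Math. J. 62 (1991), 601--611.

\bibitem{LSZ} G. Lan, M. Sheng, K. Zuo, \emph{Semistable Higgs bundles, periodic Higgs bundles and representations of algebraic fundamental groups}, J. Eur. Math. Soc. 21 (2019).

\bibitem{L1} A. Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. 159 (2004), 251--276.

\bibitem{L2} A. Langer, \emph{Bogomolov's inequality for Higgs sheaves in positive characteristic}, Invent. Math. 199 (2015), 889--920.

\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I, II}, Springer, 2004.

\bibitem{Mi1} B. Minemyer, \emph{K\"ahler manifolds with an almost $1/4$-pinched metric}, arXiv:2307.15550.

\bibitem{Mi2} B. Minemyer, \emph{On ratios of Chern numbers for complex hyperbolic branched covers}, arXiv:2505.17853.

\bibitem{Mu} N. M\"uller, \emph{Characterising ball quotients through their (higher) Chern numbers}, arXiv:2602.05509.

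\bibitem{OV} A. Ogus, V. Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES 106 (2007), 1--138.

\bibitem{Sa} J. H. Sampson, \emph{Applications of harmonic maps to K\"ahler geometry}, Contemp. Math. 49 (1986), 125--134.

\bibitem{Siu} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. 112 (1980), 73--111.

\bibitem{ST} M. Stover, D. Toledo, \emph{Residual finiteness for central extensions of lattices in $\mathrm{PU}(n,1)$ and negatively curved projective varieties}, arXiv:2108.12404.

\bibitem{Sun} H. M. Sun, \emph{Bogomolov type inequalities and Frobenius semipositivity}, arXiv:2504.16829.

\bibitem{Y} S.-T. Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. USA 74 (1977), 1798--1799.

\bibitem{YZ} S.-T. Yau, F. Zheng, \emph{Negatively $\frac14$-pinched Riemannian metric on a compact K\"ahler manifold}, Invent. Math. 103 (1991), 527--535.

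\end{thebibliography}
\end{document}
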